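# Linear growth for quadratic points on the quintic del Pezzo surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the split del Pezzo surface of degree five over $\mathbb Q$. We count quadratic points of anticanonical height at most $B$ on $X$, over all quadratic fields at once. Outside an explicit closed set, their number lies between constant multiples of $B(\log B)^5$ and $B^{1+\epsilon}$. This proves the linear growth conjecture of Batyrev and Manin for $\operatorname{Hilb}^2X$, together with the lower bound predicted by Manin. The proof is a descent on the height which plays two fibrations against each other. Its analytic input is a new mean value theorem for Hecke characters in which the quadratic field varies.

## 1. Introduction

A quadratic point on a variety $X/\mathbb Q$, taken with its conjugate, is a rational point of $\operatorname{Sym}^2X$. When $X$ is a del Pezzo surface, the resolution $\operatorname{Hilb}^2X$ is a smooth weak Fano fourfold of Picard rank $\rho(X)+1$. The conjectures of Batyrev–Manin [BM] and Peyre [Pey] therefore predict the number of quadratic points of bounded height.

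Schmidt [Sch] counted the quadratic points of $\mathbb P^2$. Le Rudulier [LeR] matched his formula with the prediction and treated $\mathbb P^1\times\mathbb P^1$. Balestrieri, Destagnol, Lyczak, Park and Rome [BDLPR] settled a family of non-split quadrics. They also showed how, for any del Pezzo surface, the Tamagawa numbers of the base changes $X_K$ add up to that of $\operatorname{Hilb}^2X$. The surfaces counted in these works are homogeneous, and the proofs sum a uniform version of Schanuel's theorem over the fields.

The split quintic surface is among the next targets named in [BDLPR]. Over a fixed number field, Tschinkel [Tsc] proved the bound $B^{1+\epsilon}$ for it. The asymptotic formula is due to de la Bretèche [Bre] over $\mathbb Q$ and to Bernert–Derenthal [BD] in general. These results are not uniform in the field, whereas quadratic points of height $B$ involve discriminants as large as a power of $B$.

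### 1.1. Main results

From now on $X$ is the split quintic del Pezzo surface. It has ten lines and five conic bundles $X\to\mathbb P^1$. Borrowing a term from [BDLPR], we call a quadratic point *pristine* if it lies on no line and its images under all five conic bundles are irrational. Some such condition is needed, since a single smooth rational fibre already carries $\gg B^{3/2}$ quadratic points.

Let $\mathcal U\subseteq\operatorname{Hilb}^2X(\mathbb Q)$ be the cothin set of conjugate pairs of pristine points. The anticanonical height of $[x,\bar x]$ is the anticanonical height $H(x)$ of $x$ relative to $\mathbb Q(x)$. Write $N(\mathcal U,B)$ for the counting function. The Manin–Peyre prediction is $N(\mathcal U,B)\sim cB(\log B)^5$.

**Theorem 1.1.** *Let $\epsilon>0$.*

(a) *We have $N(\mathcal U,B)\ll_\epsilon B^{1+\epsilon}$.*

(b) *For every cothin subset $\mathcal U'\subseteq\mathcal U$ and all large $B$, we have $N(\mathcal U',B)\gg B(\log B)^5$.*

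Pairs of rational points off the lines contribute $O(B^{1+\epsilon})$ by [Tsc]. So (a) gives linear growth on a Zariski open subset of $\operatorname{Hilb}^2X$. This appears to be the first time that the exponent has been found for a del Pezzo surface with finite automorphism group. The asymptotic formula itself is not proved here.

Peyre's constant for $X_K$ has size $|D_K|^{-1+o(1)}$, where $D_K$ is the discriminant of $K$. By (a), the sum of $H(x)^{-1-\epsilon}$ over the pristine points of all quadratic fields converges. Markov's inequality then gives essentially this dependence on the field for almost all fields, at all heights.

**Corollary 1.2.** *Let $\delta,\epsilon>0$. For all but $O(D^{1-\delta})$ quadratic fields $K$ with $|D_K|\le D$, and for every $B\geq1$, there are at most $B^{1+\epsilon}D^{\delta-1}$ pristine points of height at most $B$ in $X(K)$.*

### 1.2. An additional result

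Let $\mathcal F(D,Q)$ be the set of pairs $(K,\chi)$ of the following kind. The field $K$ is quadratic with $D/2<|D_K|\le D$, and $\chi$ is a non-trivial character of $\mathbb A_K^\times/K^\times\mathbb R_{>0}$ whose conductor has norm at most $Q$. The infinite component of $\chi$ is trivial if $K$ is imaginary, and is $|x_1/x_2|^{i\tau}$ with $|\tau|\le1$ if $K$ is real. There are about $D^{3/2}Q^2$ such pairs.

**Theorem 1.3.** *There is an absolute constant $A$ such that*
$$\sum_{\mathcal F(D,Q)}|L(\tfrac12+it,\chi)|^4\ll_\epsilon(1+|t|)^A(DQ)^\epsilon D^{3/2}Q^3.$$

For bounded $Q$ this is the Lindelöf hypothesis on average. The large sieve for Hecke characters [Duk] concerns a fixed field, while here the saving comes from the average over fields.

### 1.3. Sketch of the proof and roadmap

A point of $X(K)$ off the lines is a configuration of five points of $\mathbb P^1(K)$, that is, of five rational points on a quadric surface. We may fix the quadric and move the points. We may also fix the points and move the quadric in a lattice of rank five. Lattices of this kind are used by Eskin–Katznelson [EK] and Browning–Le Boudec–Sawin [BLS].

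Suppose the growth exponent exceeds $1$, and consider configurations which attain it. If three of the points can move, we make them congruent modulo a prime and pass to a neighbouring lattice, much as in the determinant method [HB]. If the quadric can move, we take differences in its lattice. Either operation preserves the excess of points while lowering the height, which is impossible. Two variance estimates show that one of the operations is always available.

Section 2 sets up the two descriptions. Section 3 proves the mean value theorem, and Section 4 deduces the variance estimates. Section 5 counts the degenerate quadrics which arise as differences. The descent occupies Section 6 and the lower bound Section 7.

## Notation

The parameter $B$ is large, and all other size parameters lie between fixed powers of $B$. We write $U\lesssim V$ if $U\ll_\epsilon B^\epsilon V$ for all $\epsilon>0$. Implied constants never depend on the field. The divisor bound is used without comment, $\tau(n)$ is the divisor function, and $\mathrm e(x)=e^{2\pi ix}$.

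Absolute values $|\cdot|_w$ are normalised so that the product formula holds. We put $G=\mathrm{PGL}_2$. Haar measures give volume $1$ to $\mathcal O_w$, $\mathcal O_w^\times$ and $G(\mathcal O_w)$, and are fixed at the infinite places. Then $\mathbb A_K/K$ has volume $\asymp|D_K|^{1/2}$. By Siegel's theorem, $\mathbb A_K^\times/K^\times\mathbb R_{>0}$ has volume $|D_K|^{1/2+o(1)}$.

## 2. Preliminaries

### 2.1. Points on a line

We identify $X$ with $\overline M_{0,5}$. The complement of the lines is $M_{0,5}$, and the conic bundles are the five cross-ratios.

Let $K$ be a quadratic field. A *circle* is a $G(K)$-translate of $\mathbb P^1(\mathbb Q)\subseteq\mathbb P^1(K)$. The map $v\mapsto v\otimes\bar v$ identifies $\mathbb P^1(K)$ with the rational points of a quadric surface, and circles with the plane sections having more than one point. A tuple is *generic* if no four of its entries lie on a circle. Pristine points are the $G(K)$-orbits of generic $5$-tuples.

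Take $n\in\{4,5\}$ distinct points, represented by vectors $v_i\in K^2$, and put $p_{ij}=\det(v_i,v_j)$. Define
$$H(\mathbf v)=\prod_w\max_\pi\prod_{ij\in\pi}|p_{ij}|_w,$$
where $\pi$ runs over the $n$-cycles of the complete graph. For $n=5$ this is an anticanonical height, and Theorem 1.1 does not depend on which one is used. For $n=4$ it is comparable to the square of the height of the cross-ratio.

Let $\|\cdot\|_w$ be the maximum norm, the Euclidean norm, or the square of the Hermitian norm, according as $w$ is finite, real or complex. For $g\in G(\mathbb A_K)$ put
$$h_g(v)=\prod_w\frac{\|g_wv\|_w^2}{|\det g_w|_w},\qquad d_w(v,v')=\frac{|\det(g_wv,g_wv')|_w}{\|g_wv\|_w\|g_wv'\|_w}\le1,$$
and $d_\infty=\prod_{w\mid\infty}d_w$. Two points are *congruent* at a finite place $w$ if $d_w<1$. For $v\ne v'$ the product formula gives
$$\prod_wd_w(v,v')=\big(h_g(v)h_g(v')\big)^{-1/2}.\tag{2.1}$$
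So two distinct points of height $B^{O(1)}$ are congruent at only $O_\delta(1)$ primes of norm above $B^\delta$. Also, points with $h_g\le A$ satisfy $d_\infty\ge1/A$ in pairs, whence
$$n(g,A):=\#\{v:h_g(v)\le A\}\ll1+A.\tag{2.2}$$
Directly from the definitions,
$$\prod_ih_g(v_i)=H(\mathbf v)\prod_w\Big(\max_\pi\prod_{ij\in\pi}d_w(v_i,v_j)\Big)^{-1}\ge H(\mathbf v).\tag{2.3}$$

At a finite place of norm $q$, the cosets $G(\mathcal O_w)g_w$ are the vertices of the Bruhat–Tits tree. The neighbours of a vertex correspond to the residue classes $\ell\in\mathbb P^1(\mathbb F_q)$. A *step towards $\ell$* divides $h_g(v)$ by $q$ if $g_wv$ reduces to $\ell$, and multiplies it by $q$ otherwise. These heights and distances, and the next lemma, also make sense for $K=\mathbb Q$.

**Lemma 2.1.** *Let $\mathbf v$ consist of $n\in\{4,5\}$ distinct points.*

(a) *There is a $g^0$ for which, at every place, the close pairs are disjoint. Here "close" means congruent at a finite place, and $d_w$ below a small absolute constant at an infinite place. Moreover $\prod h_{g^0}(v_i)\asymp H(\mathbf v)$.*

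(b) *The set of $g$ with $\prod h_g(v_i)\le B$ has volume $\lesssim(B/H(\mathbf v))^{1/2}$.*

*Proof.* (a) A step towards three congruent points lowers $\prod h_g(v_i)$, so we choose each $g_w$ to minimise the local factor in (2.3). At infinite places we come within a factor $2$ of the infimum, and argue in the same way. The last claim holds because some $n$-cycle avoids all close pairs.

(b) Put $\sigma=\frac12+\epsilon$. It suffices to show $\int(H/\prod h_g(v_i))^\sigma dg\lesssim1$, and this integral is a product of local ones.

A step away from $g^0$ towards $k$ of the points multiplies $\prod h_g(v_i)$ by $q^{n-2k}$. Here $k\le2$, and $k=2$ occurs for at most $\ell_w=-\sum_{i<j}\log_qd_w(v_i,v_j)$ steps. So the local integral is $1+O(q^{-1-2\epsilon})$ if $\ell_w=0$, and $O(1+\ell_w)$ in general. By (2.1) the product over finite places is $\lesssim1$.

At an infinite place, use polar coordinates $(\tau,\omega)\in[1,\infty)\times\mathbb P^1(K_w)$ about $g^0$. The measure is $\ll d\tau\,d\omega$, and $h_g(v_i)/h_{g^0}(v_i)\asymp\tau^{-1}+\tau d_w(v_i,\omega)^2$. All but two of these factors are $\gg\tau$. By Cauchy–Schwarz the $\omega$-integral is $\ll\tau^{-1-(n-4)\sigma}$. For $n=4$ it is also $\ll\tau^{-1}(\tau d)^{-2\sigma}$, where $d$ is the least distance between the points. So the local integral is $O(\log B)$. ∎

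### 2.2. Gram matrices

By a *matrix* we mean a symmetric integral $5\times5$ matrix $\mathbf e=(e_{ij})$ with zero diagonal.

Given $g$ and $\mathbf v$, let $\mathfrak a_i^{-1}$ and $\mathfrak c^{-1}$ be the fractional ideals generated locally by the coordinates of $g_wv_i$ and by $\det g_w$. The ideal $\mathfrak e_{ij}=p_{ij}\mathfrak a_i\mathfrak a_j\mathfrak c^{-1}$ is integral. Define
$$e_{ij}=N(p_{ij})\frac{N\mathfrak a_i\,N\mathfrak a_j}{N\mathfrak c},\qquad\text{so that}\qquad|e_{ij}|=N\mathfrak e_{ij}=\sqrt{h_g(v_i)h_g(v_j)}\;d_\infty(v_i,v_j).\tag{2.4}$$
The matrix $\mathbf e$ determines $N\theta$ and $N(1-\theta)$ for each cross-ratio $\theta$. Hence it determines a pristine point up to $O(1)$ choices.

**Lemma 2.2.** *If $\mathbf v$ is generic, there is a primitive $\mathbf c\in\mathbb Z^5$ with $\mathbf e\mathbf c=0$ and*
$$0<|c_i|\le2|D_K|^{-1/2}\prod_{j\ne i}h_g(v_j)^{1/2}.$$

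*Proof.* Up to a scalar, $\mathbf e$ is the Gram matrix of the five vectors $N\mathfrak a_i\cdot v_i\otimes\bar v_i\in K^4$. The determinant of the last four is $\pm(\omega-\bar\omega)N\mathfrak c^2$, where
$$\omega=p_{23}p_{45}\,\overline{p_{24}p_{35}}\;N\mathfrak c^{-2}\prod_{j\ge2}N\mathfrak a_j.$$
This element generates $\mathfrak e_{23}\mathfrak e_{45}\overline{\mathfrak e_{24}\mathfrak e_{35}}$, and its conjugates are at most $\prod_{j\ge2}h_g(v_j)^{1/2}$ in modulus. So $(\omega-\bar\omega)/\sqrt{D_K}$ is an integer of the stated size. It is non-zero by genericity. Now apply Cramer's rule. ∎

In the converse we also allow $K=\mathbb Q\times\mathbb Q$. Then $x$ is a pair of rational points, $H(x)$ is the product of their heights, and $N(p_{ij})$ is the product of their determinants.

**Lemma 2.3.** *Let $x\in M_{0,5}(K)$ and $\prod L_i^2=B$. The number of matrices $e_{ij}=\kappa\lambda_i\lambda_jN(p_{ij})$ with $\kappa,\lambda_i\in\mathbb Q^\times$ and $|e_{ij}|\le L_iL_j$ is $\lesssim(B/H(x))^{1/2}$. There are none unless $H(x)\ll B$.*

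*Proof.* Let $\mathbf e^0$ be the matrix (2.4) for $g^0$. Above each place of $\mathbb Q$, the close pairs form a union of at most two matchings. Such a graph is contained in a $5$-cycle or is a $4$-cycle. Its complement thus contains a $5$-cycle, or two triangles with one common vertex. In both cases the edges of this subgraph carry positive weights with sum $2$ at every vertex.

Write $v_p(e_{ij}/e^0_{ij})=s_i(p)+s_j(p)$, where the $s_i(p)\in\frac12\mathbb Z$ are congruent modulo $1$. These numbers determine $\mathbf e$ up to signs. Put $t(\mathbf e)=\prod_pp^{2\sum_is_i(p)}$. The weights at infinity show that $B\gg H(x)t(\mathbf e)$.

At $p$ we have $s_i+s_j\ge0$ on the subgraph, so the weights give $\sum s_i\gg\max|s_i|$. If $p\nmid\prod e_{ij}^0$, then $s_i+s_j\geq0$ for all pairs, so $\sum s_i\ge1$ unless $\mathbf s=0$. Therefore $\sum_{\mathbf e}t(\mathbf e)^{-1/2-\epsilon}\lesssim1$, which proves the lemma. ∎

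### 2.3. Boxes

Let $\Omega_D$ be the disjoint union of the spaces $G(\mathbb A_K)/G(K)$ with $D/2<|D_K|\le D$, and give it the measure $\mu=D^{-5/2}dg$. A *box* is a tuple $(D;A_1,\dots,A_5)$. We always write $M=A/\sqrt D$, with matching decorations. This is roughly the mean of $n(g,A)$. Define
$$R=\frac1{\prod M_i}\int_{\Omega_D}\#\{\mathbf v\text{ generic}:h_g(v_i)\le A_i\}\,d\mu=\frac1{\prod A_i}\sum_x\operatorname{vol}\{g:h_g(v_i)\le A_i\}.\tag{2.5}$$
Here $x=[\mathbf v]$ runs over the pristine points of these fields, and the equality is unfolding.

**Lemma 2.4.** *Fix $K$ with $|D_K|\asymp D$, and let $J\ge1$. Summing over the orbits of generic $4$-tuples,*
$$\sum_{[\mathbf v]}\operatorname{vol}\{g:h_g(v_i)\le A_i,\ d_\infty(v_3,v_4)\le1/J\}\lesssim\frac{A_1A_2A_3A_4}{J\sqrt D}.$$

*Proof.* Put $F^2=\prod A_i$. Suppose that $\theta=p_{13}p_{24}/p_{12}p_{34}$ has height about $H\ll F$. Its primitive minimal polynomial $aT^2+bT+c$ has coefficients $O(H)$, and $1\le a\le|e_{12}e_{34}|\le F/J$. We have $b^2-4ac=D_Ky^2$ with $1\le y\ll H/\sqrt D$. For each $y$ there are $O(HF/(Jy\sqrt D))$ values of $b$, and then $ac\ne0$ is known. So there are $\lesssim HF/(J\sqrt D)$ values of $\theta$. Each has volume $\lesssim F/H$ by Lemma 2.1. ∎

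Taking $J=1$, and applying (2.2) to an index with $A_i\ge1$, we see that
$$\text{a single field contributes}\lesssim D^{-1/2}\text{ to }R.\tag{2.6}$$

## 3. A mean value theorem for Hecke characters

For $w\in C_c^\infty(\mathbb R_{>0})$ put $S(\chi;w,N)=\sum_{\mathfrak a}\chi(\mathfrak a)w(N\mathfrak a/N)$. Given $w_1,w_2$ and $N=N_1N_2$, let
$$\mathcal S=\sum_{\mathcal F(D,Q)}|S(\chi;w_1,N_1)S(\chi;w_2,N_2)|^2.$$

**Theorem 3.1.** *We have $\mathcal S\lesssim D^{3/2}Q^2N(1+N/D)$.*

We deduce this and Theorem 1.3 in §3.4 from the following proposition.

**Proposition 3.2.** *If $\int w_1=\int w_2=0$, then*
$$\mathcal S\lesssim Q\sqrt D\,\big(NDQ+QN^2+N^3/D\big).$$
*For weights of fixed support, the constant depends polynomially on finitely many of their derivatives.*

### 3.1. A positive definite kernel

We may fix the sign of $D_K$ and assume that the conductor has norm in $(Q/2,Q]$. Let
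$$a(m)=\sum_{m_1m_2=m}w_1(m_1/N_1)w_2(m_2/N_2)$$
if $m$ is squarefree, has no prime factor below $19$, and lies in a fixed class modulo $8$. Let $a(m)=0$ otherwise.

It suffices to prove the proposition with $\sum_{\mathfrak m}a(N\mathfrak m)\chi(\mathfrak m)$ in place of the product of the two sums. Indeed, divide $L(s_1,\chi)L(s_2,\chi)$ by
$$\prod_{p\ge19}\Big(1+(p^{-s_1}+p^{-s_2})\sum_{N\mathfrak p=p}\chi(\mathfrak p)\Big).$$
The quotient has a majorant, independent of $\chi$, which converges for $\operatorname{Re}s_i>\frac12$. The claim then follows from Minkowski's inequality.

Let $\Delta$ be a non-square integer of the chosen sign. Put $K=\mathbb Q(\sqrt\Delta)$ and $\mathcal O=\mathbb Z[\sqrt\Delta]$. For $f\ge1$ we define a function $\Phi=\varphi\prod_p\Phi_p$ on $K^\times$.

Fix a smooth even $\varphi_0$, supported in $[-\frac1{10},\frac1{10}]$, such that $\int\varphi_0(t)e^{i\tau t}dt$ is non-negative, and is at least $1$ for $|\tau|\le2$. Put $\varphi(\theta)=\varphi_0(t)$ if $N\theta>0$ and $\theta/\sqrt{N\theta}$ has conjugates $e^{\pm it}$ with $|t|\le\pi$, or $e^{\pm t}$. Put $\varphi(\theta)=0$ otherwise. For $p^i\,\|\,f$ and $\gamma\in\mathcal O_p$, let
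$$\Psi_p(\gamma)=\#\{0\le a\le i:\gamma\in p^a\mathcal O_p,\ p^{a+i}\mid N\gamma\}.$$

- If $p$ is odd and $p^2\nmid\Delta$, put $\Phi_p(\theta)=\Psi_p(\gamma)$, where $\gamma$ generates the numerator of $(\theta-1)\mathcal O_p$.
- For the other $p$, put $\Phi_p(\theta)=\Psi_p((\theta-1)/2)$ on $\mathcal O_p^\times\cap(1+2\mathcal O_p)$, and $\Phi_p=0$ elsewhere.

**Lemma 3.3.** *The product $\prod_p\Phi_p$ is a sum of indicator functions of subgroups of $K^\times$. If $\Delta$ is squarefree, these include $\{\theta\equiv1\bmod^\times4\mathfrak f\}$ for every ideal $\mathfrak f$ with $4N\mathfrak f=f$.*

*Proof.* We show that $\Psi_p$ is a sum of indicator functions of ideals. With $I_j=\{\gamma:p^j\mid N\gamma\}$ we have $\Psi_p=\sum_a1_{p^aI_{i-a}}$.

Suppose first that $\mathcal O_p$ is maximal. If $p$ does not split, each $I_j$ is an ideal. If $p$ splits, $\Psi_p$ is the sum of the indicator functions of the ideals of norm $p^i$. Indeed, for $\gamma$ with valuations $v,v'$, both sides equal $1+\min(i,v,v',v+v'-i)$ when $v+v'\ge i$, and vanish otherwise.

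Now let $\mathcal O_p$ have conductor $p^c$. For $j\le2c$, the set $I_j=p^{\lceil j/2\rceil}\mathbb Z_p+p^c\mathcal O_{K,p}$ is an ideal. The terms with $a\le i-2c$ add up to the function for the maximal order with exponent $i-2c$, evaluated at $\gamma/p^c$.

For squarefree $\Delta$, only $p=2$ can have $c>0$, and then $c=1$. The second claim follows from these descriptions. ∎

Thus $\Phi$ is positive definite, and so
$$\mathcal Q(a)=\sum_{\mathfrak m,\mathfrak n}a(N\mathfrak m)\overline{a(N\mathfrak n)}\sum_{(\theta)=\mathfrak m/\mathfrak n}\Phi(\theta)=\sum_\theta\Phi(\theta)\sum_gr_K(g)a(gm)\overline{a(gn)}$$
is non-negative. Here $m,n$ are the norms of the numerator and denominator of $(\theta)$, and $r_K(g)$ counts ideals of norm $g$. Let $\mathcal Q^+_{\Delta,f}$ be the last expression with $\tau(g)$ in place of $r_K(g)$. Since $a$ is supported on squarefree integers,
$$\mathcal Q^+_{\Delta,f}=\sum_{g'}\prod_{p\mid g'}(2-r_K(p))\;\mathcal Q\big(a(g'\,\cdot)\big)\ge\mathcal Q(a).$$

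Choose smooth $W,W_1\ge0$, compactly supported in the appropriate open half-lines, with $W\ge1$ on $\pm[\frac18,1]$ and $W_1\ge1$ on $[2,4]$. Put
$$\mathcal K=\sum_{\Delta,f}W(\Delta/D)W_1(f/Q)\,\mathcal Q^+_{\Delta,f}.$$
Keep only squarefree $\Delta$, the subgroups named in Lemma 3.3, and the diagonal block of ideals coprime to $\mathfrak f$. Expanding in characters of $\mathbb A_K^\times/K^\times\mathbb R_{>0}$ gives
$$\sum_{(K,\chi)}\Big|\sum_{\mathfrak m}a(N\mathfrak m)\chi(\mathfrak m)\Big|^2\lesssim Q\sqrt D\,\mathcal K.$$
It remains to prove that $\mathcal K\lesssim\mathcal E:=NDQ+QN^2+N^3/D$.

The only rational $\theta$ that occurs is $1$, and it contributes $\lesssim NDQ$. The others have the form $\theta=1+2(x+y\sqrt\Delta)/n$ with integers $x$ and $y\ne0$. Their primitive minimal polynomial is $nT^2-(m+n-4l)T+m$, where $x=\frac14(m-n)-l$ and
$$y^2\Delta=x^2-nl=\lambda:=(l-z_-^2)(l-z_+^2),\qquad z_\pm=\tfrac12(\sqrt m\pm\sqrt n).$$
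Since $m,n$ are odd and squarefree, $\gcd(m,n,l)=1$ implies that no prime $p$ with $p^2\mid\lambda$ divides $mn$. Hence every solution $(m,n,l,y)$ with $\gcd(m,n,l)=1$ does give such a $\theta$.

The finite part of $\Phi(\theta)$ vanishes unless $l=fk$ for an integer $k$, and then it equals $\tau(\gcd(f,k,y))$. Also $\varphi(\theta)=\varphi_1(\kappa)$, where $\kappa=(m+n-4l)/2\sqrt{mn}$ and $\varphi_1$ is smooth and supported near $1$.

We add the terms in which $\lambda/y^2$ is a square and $k\neq0$. Because $16\lambda=(m+n-4l)^2-4mn$, they total $\lesssim N\cdot(N/\sqrt D)\cdot\sqrt D=N^2$.

Next we open $\tau(\gcd(f,k,y))$ as a sum over common divisors $\delta$. We retain the condition $(mn,y)=1$, and detect $\gcd(m,n,l)=1$ by Möbius inversion over $d$. For squarefree $d$ we use
$$1_{d\mid fk}=\sum_{d=d_1d_2d_3}\mu(d_3)1_{d_1d_3\mid f}1_{d_2d_3\mid k}.$$
After rescaling $f,k,y$, we are left with sums
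$$\Sigma=\sum_{y\ge1}\ \sum_{(mn,\delta y)=1}\alpha(m)\overline{\alpha(n)}\sum_{\substack{f,\ k\ne0\\ \delta^2y^2\mid\lambda}}W_1(f/F)\,\Omega,\qquad\Omega=W\Big(\frac\lambda{\delta^2y^2D}\Big)\varphi_1(\kappa).$$
Here $l=\delta^2cfk$, $c=dd_3$, $F\le Q/\delta$ and $\alpha(m)=a(gm)1_{d\mid m}$. Note that $c$ is coprime to $\delta y$ in every non-zero term. It suffices to prove
$$\Sigma\lesssim\mathcal E/(g\delta d).\tag{3.1}$$
We write $N$ for $N/g$ from now on, which accounts for the factor $1/g$. Then $y\ll Y:=N/(\delta\sqrt D)$.

We split $\Sigma$ by Poisson summation in $k$ into the zero frequency and the rest.

### 3.2. The non-zero frequencies

Fix $y$ and put $q=y^2$. Localise $|k|$ smoothly to size $F'$, with a fixed sign, so that $|l|\asymp L=\delta^2cFF'\ll N$. We allow all dyadic $F'\geq B^{-A}$ for a large constant $A$. Smaller $F'$ have empty sums and negligible zero frequencies.

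*The weight.* On the support of $\Omega$ we have $z_+^2-l\asymp N$, and so $|z_-^2-l|\asymp Z^2$ with $Z=\delta y\sqrt{D/N}$. Put $T=1+L/Z^2\ll(Y/y)^2$.

- If $L\ll Z^2$, the weight is a smooth bump in $(z_-,\sqrt{|l|},z_+)$ on the scales $(Z,\sqrt L,\sqrt N)$.
- Otherwise $l>0$, and it is a sum of two bumps in $(z_-\mp\sqrt l,\sqrt l,z_+)$ on the scales $(Z/\sqrt T,\sqrt L,\sqrt N)$.

By Fourier inversion it is an average, of total mass $O(1)$, of phases
$$\mathrm e\big(\xi_1\sqrt m-\xi_2\sqrt n+\xi\sqrt{|fk|}\big).$$
Apart from negligible tails, $|\xi|\sqrt{FF'}\lesssim T$. Each of $\xi_1,\xi_2$ has a rapidly decaying marginal density on the scale $\sqrt T/Z$.

*The congruence.* Work in $\prod_{p\mid\delta y}\mathbb Z_p$, and let $\nu$ run over representatives of its $\lesssim1$ unit square classes. The congruence $\delta^2y^2\mid\lambda$ holds exactly when, for some $\nu$ and some units $u,v$,
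$$m=\nu u^2,\qquad n=\nu v^2,\qquad l\equiv\nu\Big(\frac{u-v}2\Big)^2\pmod{\delta^2y^2}.$$
This is because the two roots of $\lambda$ in $l$ differ by the unit $\nu uv$. At $p=2$ we use $m\equiv n\bmod8$. The number of suitable pairs $(u,v)$ is $2^{\omega(\delta y)}$. Detecting the congruence by additive characters leads to
$$\frac1{\delta q}\sum_{t\bmod\delta q}\mathcal A(t,\xi_1)\overline{\mathcal A(t,\xi_2)}\,\mathcal C(-t),$$
where
$$\mathcal A(t,\xi_1)=\sum_m\alpha(m)\mathrm e(\xi_1\sqrt m)\sum_{\nu u^2=m}\mathrm e\Big(\frac{t\,(u-1)/2}{\delta q}\Big),\qquad\mathcal C(t)=\sum_{f,k}V(f,k)\sum_{\substack{w\bmod q\\ \nu w^2\equiv cfk}}\mathrm e\Big(\frac{tw}q\Big).$$
Here $u$ runs over units, and $V$ is $\mathrm e(\xi\sqrt{|fk|})$ times a bump on the scales $(F,F')$.

Let $r\mid q$. Summing $|\mathcal A|^2$ over the multiples $t$ of $q/r$ leaves pairs $m\equiv m'\bmod\delta r$. Averaging over $\xi_1$ leaves $|m-m'|\lesssim Z\sqrt{N/T}$. Hence, on average over $\xi_1$,
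$$\frac1{\delta q}\sum_{(q/r)\mid t}|\mathcal A(t,\xi_1)|^2\lesssim\frac N{dq}\Big(r+y\sqrt{D/T}\Big).\tag{3.2}$$

Now detect the congruence in $\mathcal C$ by reduced fractions $a/r$ with $r\mid q$, and apply Poisson summation in $f$ and $k$. Only $t=(q/r)t_1$ survive, and
$$\mathcal C(t)=\sum_r\frac1{r^2}\sum_{j_1,j_2}\widehat V\Big(\frac{j_1}r,\frac{j_2}r\Big)\sum_{a\bmod r}^*\ \sum_{w\bmod r}\mathrm e\Big(\frac{a\nu w^2+t_1w+\overline{ac}\,j_1j_2}r\Big).$$
The zero frequency is the part $j_2=0$, so let $j_2\ne0$.

Write $r=r_0r_1^2$ with $r_0$ squarefree, so that $r_0r_1\mid y$. Evaluating the Gauss sum over $w$ leaves, at each prime power, a Ramanujan sum or a Gauss sum over $a$. This bounds the complete sum by
$$\ll r_0r_1\gcd(r_1^2,\ ct_1^2-4\nu j_1j_2).$$
We fix the value $\rho$ of this gcd.

We have $\widehat V\ll FF'$. It is negligible unless
$$|j_1|\lesssim\frac{T_\xi r}F,\qquad|j_2|\lesssim\frac{T_\xi r}{F'},\qquad\Big|\frac{j_1j_2}{r^2}\mp\frac{\xi^2}4\Big|\lesssim\frac{T_\xi}{FF'},$$
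where $T_\xi=1+|\xi|\sqrt{FF'}\lesssim T$. For the third condition, note that $\partial_f\partial_k\pm\pi^2\xi^2$ sends $V$ to $T_\xi/FF'$ times a function of the same kind.

If $j_1\ne0$, the product $j_1j_2$ lies in a given interval and in $O(1)$ classes modulo $\rho$. So there are $\lesssim1+Tr^2/(\rho FF')$ pairs, and none unless $r\gtrsim F'/T$. They contribute $\lesssim FF'/\sqrt r+Ty$ to $\mathcal C(t)$.

If $j_1=0$, the third condition forces $T_\xi\lesssim1$. The contribution is then $\lesssim F\rho/r_1$. Moreover $\rho\mid t_1^2$, so (3.2) applies with some divisor of $r$ which is at most $r/\sqrt\rho$.

By Cauchy–Schwarz and (3.2), the total for a given $y$ is
$$\lesssim\frac Nd\Big(\frac{FF'}y+Ty+\frac{F\sqrt{F'D}}y+\sqrt{DT}+F\sqrt D\Big).$$
We sum over $y\ll Y$, using $FF'\ll N/\delta^2$, $F\le Q/\delta$ and $T\ll(Y/y)^2$. The result is
$$\lesssim\frac1{\delta d}\Big(N^2+\frac{N^3}D+N^{3/2}\sqrt{DQ}+QN^2\Big),$$
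which is acceptable for (3.1).

### 3.3. The zero frequency

Let $\sigma(y)/y^2$ be the density of the $k$ with $\delta^2y^2\mid\lambda$, and put $\sigma(y)=0$ if $(mn,\delta y)>1$. Since $\lambda=\frac14mn(\kappa^2-1)$, we have $\int\Omega\,dl=\delta y\sqrt D\,\Theta(\delta y\sqrt{D/mn})$, where
$$\Theta(x)=x\int W(u)\frac{\varphi_1(\sqrt{1+4x^2u})}{\sqrt{1+4x^2u}}\,du.$$
This function is smooth and compactly supported on $[0,\infty)$, and it vanishes at $0$. So the zero frequency is $\ll\delta^{-1}\sqrt D\max_f|\mathcal M|$, where
$$\mathcal M=\sum_{m,n}\alpha(m)\overline{\alpha(n)}\sum_y\frac{\sigma(y)}y\,\Theta\big(\delta y\sqrt{D/mn}\big).$$

Write $y=y_1y_2$ with $y_1\mid(2\delta f)^\infty$ and $(y_2,2\delta f)=1$. There are $\lesssim1$ values of $y_1$, and we fix one. Let $\rho$ be least with $\gcd(f,y_1^2)\mid\rho^2$, so that $\rho$ divides both $f$ and $y_1$. Put $q_1=4\delta\rho$. The description of the congruence in §3.2 gives
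$$\sigma(y)=\iota\gcd(f,y_1^2)\,1_{m\equiv n\ (q_1)}\,1_{(m,q_1)=1}\prod_{p\mid y_2}\Big(1+\Big(\frac{mn}p\Big)-1_{p\mid mn}\Big),$$
where $\iota\in\{1,2\}$ does not depend on $m,n,y_2$.

Expand the congruence in characters modulo $q_1$. Expand the product as a sum over squarefree $r=r_1r_2\mid y_2$ of $\mu(r_2)(\frac{mn}{r_1})1_{r_2\mid mn}$. Here $r\ll Y_1:=Y/y_1$.

We sum over $y_2/r$ by Mellin inversion. The transform $\widetilde\Theta(s)$ is holomorphic for $\operatorname{Re}s>-1$, and the Dirichlet series is $\zeta(1+s)$ with some Euler factors removed. So we obtain $1/r$ times the sum of a residue at $s=0$ and an integral over $\operatorname{Re}s=-1+\epsilon$. The integral carries a factor $\lesssim r/Y_1$.

After splitting the condition $r_2\mid mn$ by inclusion–exclusion, the variables $m,n$ separate into sums
$$\sum_{d'\mid m}a(gm)\psi(m)(m/N)^{s/2},\qquad d\mid d',$$
where $\psi$ is a character modulo $q_1r_1$. We detect the class of $m$ modulo $8$ by characters too. The generating series of such a sum is $L(s_1,\psi)L(s_2,\psi)$ times an Euler product that is $\lesssim1$ for $\operatorname{Re}s_i\geq\frac12+\epsilon$.

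If $\psi$ is non-principal, the convexity bound shows that the sum is $\lesssim(Nq_1r/d)^{1/2}$, with polynomial dependence on $s$. The same holds for principal $\psi$ at $s=0$, because $\int w_i=0$ cancels both poles.

What remains is the integral for principal $\psi$. Here $r_1=1$, the characters modulo $q_1$ involved have total weight $\lesssim1/q_1$, and we sum over $m,n$ trivially. Altogether
$$\mathcal M\lesssim\frac{\rho^2}{y_1}\sum_{r\ll Y_1}\frac1r\Big(\frac{Nq_1r}d+\frac r{Y_1}\cdot\frac{N^2\gcd(r,d)}{q_1d^2r}\Big)\lesssim\frac\rho d\Big(\frac{N^2}{\sqrt D}+N\sqrt D\Big).$$
Since $\rho\ll Q$, this proves (3.1) and Proposition 3.2. ∎

### 3.4. Proofs of Theorems 1.3 and 3.1

Put $P(s)=(1-2^{s-1})(1-2^{-s})$. Multiplying a Mellin transform by $P$ corresponds to the operator
$$(\mathcal Pw)(x)=\tfrac32w(x)-\tfrac12w(x/2)-w(2x),$$
and $\int\mathcal Pw=0$. Also $P(1-s)=P(s)$, and $|P|\asymp1$ on the critical line.

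Apply the approximate functional equation [IK, Theorem 5.3] to $P(s)L(s,\chi)$. Make a dyadic partition, and use Mellin inversion to remove the dependence of the weights on $\chi$. This bounds $|L(\frac12+it,\chi)|$ by averages of $N_1^{-1/2}|S(\chi;\mathcal Pw,N_1)|$ with $N_1\lesssim\sqrt{DQ}(1+|t|)$. Proposition 3.2 with $N_2=N_1$ now gives Theorem 1.3.

For weights with integral zero it follows that
$$\mathcal S\lesssim D^{3/2}Q^2N\big(1+\min(N/D,Q)\big).\tag{3.3}$$
For $N\le DQ$ this is Proposition 3.2. For $N>DQ$ it follows from Theorem 1.3 by Mellin inversion.

For an arbitrary weight, expanding $1/P$ on the critical line gives
$$N_1^{-1/2}S(\chi;w,N_1)=2\sum_{i\in\mathbb Z}2^{-|i|/2}(2^iN_1)^{-1/2}S(\chi;\mathcal Pw,2^iN_1).$$
Theorem 3.1 follows from (3.3) and Minkowski's inequality. ∎

## 4. Two variance estimates

We show that $n(g,A)$ is rarely much larger than $M$, even when $g$ is required to have one or two points of small height. Fix $\delta>0$ and let $n\ge B^\delta(1+M)$.

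Put $\varrho(z)=\prod_w\|(z_w,1)\|_w$. In the Iwasawa coordinates $g=k\left(\begin{smallmatrix}a&z\\0&1\end{smallmatrix}\right)$ we have
$$dg=d^\times a\,dz,\qquad h_g(\infty)=|a|,\qquad h_g(\theta)=\varrho(a\theta+z)^2/|a|\quad(\theta\in K).$$

**Proposition 4.1.** *The set of $g\in\Omega_D$ with $n(g,A)\ge n$ and $n(g,A')\ge1$ has measure $\lesssim MM'/n^2$.*

*Proof.* Unfold so that the point of height at most $A'$ is $\infty$, and write $z=ax$. Then $a\in\mathbb A_K^\times/K^\times$ and $x\in\mathbb A_K/K$, with measure $|a|\,d^\times a\,dx$. By a dyadic decomposition we may assume $|a|\asymp A'$.

Put $Z=\sqrt{AA'}$. Then $n(g,A)-1$ is at most a sum of $\lesssim1$ functions
$$n'(a,x)=\sum_{N\mathfrak e\le E}\ \sum_{\theta\in K}1_{\mathfrak e^{-1}}\big(a(\theta+x)\big)\,\psi\big(a(\theta+x)\big).$$
Here $\mathfrak e$ runs over integral ideals and the first factor is a condition at the finite places. The function $\psi\ge0$ majorises an archimedean box $|\cdot|_w\le Z_w$, and its Fourier transform is supported in the dual box. The parameters satisfy $Z_w\geq1$ and $E\prod Z_w\ll Z$.

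Let $\mathfrak d$ be the different. The Fourier coefficient of $n'$ at $\xi\in K$ vanishes unless $|\xi/a|_w\ll1/Z_w$ for all $w\mid\infty$, and it is
$$\ll\frac{\prod Z_w}{A'\sqrt D}\sum_{N\mathfrak e\le E}N\mathfrak e\cdot1_{\xi/a\in\mathfrak e\mathfrak d^{-1}}.$$
For $\xi=0$ this is $\lesssim M$. For $\xi\ne0$ it is $\lesssim Z/(A'\sqrt D)$.

The pairs $(a,\xi)$ with $\xi\neq0$ unfold to ideles $\xi/a$ for which $(\xi/a)\mathfrak d$ is integral of norm $O(DA')$. These have measure $\lesssim DA'$. So the variance in $x$, integrated over $a$, is $\lesssim A$. By Chebyshev's inequality each field contributes $\lesssim D^{-5/2}\cdot A'\sqrt D\cdot A/n^2$. There are $O(D)$ fields. ∎

**Proposition 4.2.** *Consider the $g\in\Omega_D$ with $n(g,A)\ge n$ for which there are distinct points $v_4,v_5$ with $h_g(v_i)\le A_i$ and $d_\infty(v_4,v_5)\ge B^\delta M/n$. They have measure*
$$\lesssim\frac{M_4M_5\,M}{n^2}\Big(1+M\sqrt{M_4M_5}\Big).$$

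*Proof.* Unfold so that $(v_4,v_5)=(0,\infty)$. Then $a\in\mathbb A_K^\times/K^\times$ and $z\in\mathbb A_K$. Let $\mathfrak e$ be the denominator of $z$. Restrict to dyadic ranges $|a|\asymp A'$, $N\mathfrak e\asymp E$, and $\|(z_w,1)\|_w\asymp Z_w$ for $w\mid\infty$. With $Z=\prod Z_w$, the hypotheses give
$$EZ\ll\sqrt{A_4A_5},\qquad MZ\ll B^{-\delta}n.$$

Let $z^\flat$ be the idele equal to $z$ at the primes dividing $\mathfrak e$, and to $1$ elsewhere. For $\theta\in K^\times$ put $\beta=-a\theta/z^\flat$, and write $(\beta)=\mathfrak a/\mathfrak b$ in lowest terms. Let $\mathfrak f$ be the largest divisor of $\mathfrak e$ with $\beta\equiv1\bmod^\times\mathfrak f$. The finite part of $\varrho(a\theta+z)$ is then $N\mathfrak b\,N\mathfrak e/N\mathfrak f$.

We sort the $\theta$ with $h_g(\theta)\le A$ into $\lesssim1$ types. A type prescribes $\mathfrak f$, with $N\mathfrak f\asymp F$, and dyadic ranges $N\mathfrak a\asymp N_1$ and $N\mathfrak b\asymp N_2$. For $w\mid\infty$ it prescribes dyadic ranges for $|\beta|_w$ and for $\|(a\theta+z,1)\|_w\asymp Z_w'$.

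Put $Z'=\prod Z_w'$ and $J=\prod\max(1,Z_w/Z_w')\le Z$. Then $N_2\ll\sqrt{AA'}F/(EZ')$ and $N_1/N_2\ll JZ'E/A'$, so
$$N=N_1N_2\ll AJF^2/E.\tag{4.1}$$

Drop the conditions involving $Z'_w$, and smooth the rest. This majorises the number of $\theta$ of the given type by
$$n'=\sum_{\theta}1_{\beta\equiv1\bmod^\times\mathfrak f}\ \psi(\beta)\sum_{\substack{\mathfrak a/\mathfrak b=(\beta)\\ (\mathfrak a\mathfrak b,\mathfrak f)=1}}w(N\mathfrak a/N_1)\,w(N\mathfrak b/N_2).$$
Here $\psi=1$ if $K$ is imaginary. If $K$ is real, $\psi\geq0$ is a translate of a fixed function of $\log|\beta_1/\beta_2|$ with frequencies in $[-1,1]$.

The function $n'$ does not depend on $z_\infty$. Each $\theta$ satisfies the dropped conditions for a set of $z_\infty$ of measure $\ll Z/J$.

We regard $n'$ as a function of $a\in\mathbb A_K^\times/K^\times\mathbb R_{>0}$. Its mean is $\lesssim N/(F\sqrt D)\ll MJ\ll B^{-\delta}n$. Its other Fourier coefficients are supported on characters in $\mathcal F$ of conductor dividing $\mathfrak f$. They are
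$$\lesssim(F\sqrt D)^{-1}|S(\chi;w,N_1)S(\chi;w,N_2)|,$$
with the sums restricted to ideals coprime to $\mathfrak f$. Möbius inversion removes that restriction and only shortens the sums.

A character whose conductor has norm about $F_0\ll F$ occurs for $\lesssim E/F_0$ pairs $(\mathfrak e,\mathfrak f)$. The finite adeles with denominator $\mathfrak e$ have measure $O(E)$. Integrate the squared deviation of $n'$ from its mean over $a$ and the finite part of $z$, and sum over $K$. By Theorem 3.1 and (4.1), the result is
$$\mathcal V\lesssim\frac E{F^2\sqrt D}\cdot EF\,D^{3/2}N\Big(1+\frac ND\Big)\ll E^2DAJ\Big(1+\frac{AEZ}D\Big).$$

If $n(g,A)\ge n$, then some type has $\gtrsim n$ members, and $n'$ exceeds twice its mean. Apply Markov's inequality in $z_\infty$ and then Chebyshev's inequality. The measure in question is $\lesssim D^{-5/2}(Z/J)\mathcal V/n^2$. Since $EZ\ll\sqrt{A_4A_5}$, this is the stated bound. ∎

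## 5. Degenerate matrices

We now consider sequences of boxes with $B\to\infty$, passing to subsequences freely. The *exponent* of a quantity $U$ is $\lim\log U/\log B$. Let $m_i$ and $d$ be the exponents of $M_i$ and $\sqrt D$. Let $m_{(1)}\ge\dots\ge m_{(5)}$ be the $m_i$ in decreasing order.

Suppose that $\prod A_i=B$. Put $L_i=\sqrt{A_i}$, $\Gamma=3\sqrt{B/D}$ and $C_i=\Gamma/L_i$. A *solution* is a matrix $\mathbf e$ together with a primitive vector $\mathbf c$ such that
$$\mathbf e\mathbf c=0,\qquad|e_{ij}|\le L_iL_j,\qquad0<|c_i|\le C_i.$$

Suppose that $\mathbf e$ has rank $4$ and no zero off the diagonal. It defines an isotropic quadratic form on $\mathbb Q^5/\mathbb Q\mathbf c$. Such a form is similar to the determinant on Hermitian $2\times2$ matrices over a quadratic étale algebra $K$, so $\mathbf e$ has the shape in Lemma 2.3. If $K$ is a field, the corresponding point is pristine because all $c_i\ne0$, and we call the solution *non-degenerate*. All other solutions are *degenerate*.

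**Proposition 5.1.** *Suppose that the box contains a generic tuple and that*
$$m_{(3)}\le0,\qquad m_{(2)}+m_{(3)}\le0,\qquad\sum_im_i+\max(m_{(2)},0)\le0.\tag{5.1}$$
*Then there are at most $B^{1+o(1)}$ degenerate solutions.*

*Proof.* We ignore factors $B^{o(1)}$. By (2.4) and Lemma 2.2 we have $L_iL_j\ge1$ and $C_i\ge1$. In other words, any two, and any four, of the $m_i$ have sum at least $-2d$. With (5.1) this gives
$$m_{(5)}\ge-2d,\qquad m_{(1)}+m_{(2)}\le2d,\qquad m_{(2)}-m_{(5)}\le2d.$$
Let $L_{(2)}$ be the second largest $L_i$. For every numbering of the indices we obtain
$$\begin{gathered}\prod C_i\le B,\qquad C_i\le D,\qquad L_iL_j\le D,\qquad\Gamma^3L_{(2)}\le B,\\ L_{(2)}\le\sqrt D\,L_i,\qquad\min(C_1,C_2,C_3)\le L_4L_5.\end{gathered}\tag{5.2}$$
In particular $\mathbf e=0$ contributes at most $B$.

*No zero off the diagonal.* In rank $4$ we have $K=\mathbb Q\times\mathbb Q$, and $\mathbf e$ determines $\pm\mathbf c$. There are $O(H^{1+\epsilon})$ points of height at most $H$ in $M_{0,5}(\mathbb Q)$ [Tsc, Bre]. So Lemma 2.3 gives $\lesssim B$ solutions.

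Otherwise the rank is $3$, since the principal $3\times3$ minors are non-zero. Then $e_{ij}=\kappa\lambda_i\lambda_jp_{ij}^2$ for a rational point, and the same lemma gives $\lesssim B^{1/2}$ matrices. Any two coordinates determine $\mathbf c$, so each matrix has $\ll(\prod C_i)^{2/5}\le B^{2/5}$ vectors.

*A zero entry.* Let $\mathbf e\ne0$ and $e_{45}=0$. If $\mathbf e$ has a zero row, we number it $4$ and choose the index $5$ with $L_5\le L_{(2)}$. Otherwise we assume $L_4\le L_5$.

For $\{i,j,k\}=\{1,2,3\}$ put $u_i=e_{i4}$, $u_i'=e_{i5}$ and $t_i=e_{jk}$. The matrix $(e_{ij}c_ic_j)$ has zero row sums, which gives
$$\sum c_iu_i=\sum c_iu_i'=\sum t_i/c_i=0,\qquad w_i:=c_4u_i+c_5u_i'=t_ic_jc_k/c_i.$$
For $\mathbf u\in\mathbb Z^3$ put $|\mathbf u|=\max|u_i|/L_i$, and let $\Pi=L_1L_2L_3$. There are three cases.

**(i)** *The vectors $\mathbf u,\mathbf u'$ are dependent and some $t_i$ vanishes.* After renumbering, $\mathbf e$ consists of a block $\mathbf u_0\otimes(\alpha,\beta)$ in the positions $\{1,2,3\}\times\{4,5\}$, together with its transpose. Here $\mathbf u_0$ is primitive and orthogonal to $(c_1,c_2,c_3)$, and $c_4\alpha+c_5\beta=0$.

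Let $|\mathbf u_0|\asymp\rho\le L_{(2)}$. There are $\lesssim\Gamma/\rho$ choices for $(c_4,c_5,\alpha,\beta)$. There are $\lesssim(\Gamma\rho)^2+\Gamma\rho\max C_i$ choices for the rest, the second term allowing for a zero entry of $\mathbf u_0$. The total is at most $\Gamma^3L_{(2)}+\Gamma^2D\ll B$.

In the other two cases $\mathbf t\ne0$. Let $\mathbf u_0$ be primitive along $\mathbf u$, or along $\mathbf u'$ if $\mathbf u=0$, and let $|\mathbf u_0|\asymp\rho$. Write
$$c_i=\gamma a_ja_kb_i,\qquad\gamma=\gcd(c_1,c_2,c_3),\qquad\gamma a_i=\gcd(c_j,c_k).$$
The equations force $t_i=b_i\tau_i$ and $u_{0,i}=a_i\upsilon_i$ for integers $\tau_i,\upsilon_i$ with
$$\sum a_i\tau_i=0=\sum b_i\upsilon_i.$$
Fix dyadic ranges $a_i\asymp\alpha_i$, $|b_i|\asymp\beta_i$ and $\gamma\asymp\gamma_0$. Then $\gamma_0\alpha_j\alpha_k\beta_i\ll C_i$, and $\gamma_0\le L_4L_5$ by (5.2). Moreover
$$|a_i\tau_i|\ll T_i=\alpha_iL_jL_k/\beta_i,\qquad|b_i\upsilon_i|\ll U_i=\rho\beta_iL_i/\alpha_i,\qquad T_iU_i=\rho\Pi.$$

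**(ii)** *The vectors $\mathbf u,\mathbf u'$ are independent.* Fix $c_1,c_2,c_3,\mathbf t,\mathbf u_0$, and hence $\mathbf w$. Since $\mathbf u_0\wedge\mathbf w=c_5\,\mathbf u_0\wedge\mathbf u'\ne0$, there are $\lesssim1$ choices for $c_5$, and then $O(L_5/\rho)$ for $\mathbf u'$. These determine $c_4\mathbf u$.

The number of $(\mathbf a,\boldsymbol\tau)$ is $\lesssim T_iT_j$, for any $i\ne j$, if no entry of $\boldsymbol\tau$ vanishes. It is $\lesssim\alpha_3\min(T_1,T_2)$ if $\tau_3=0$. The same holds for $(\mathbf b,\boldsymbol\upsilon)$. Using $\rho\le L_4$, we obtain the following bounds, up to symmetry.

| Zero entries | Number of $(\gamma,\mathbf a,\boldsymbol\tau,\mathbf b,\boldsymbol\upsilon)$ | Multiplied by $L_5/\rho$ |
|---|---|---|
| none | $\gamma_0T_1T_2U_1U_2\le\rho^2\Pi^2L_4L_5$ | $B$ |
| $\tau_3$ | $\gamma_0\alpha_3T_1U_1U_2\ll\rho^2\Pi\Gamma$ | $B/\sqrt D$ |
| $\upsilon_3$ | $\gamma_0T_1T_3\beta_3U_1\ll\rho\Pi\Gamma\min(L_1,L_2)$ | $BL_{(2)}/(\sqrt DL_4)$ |
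| $\tau_3,\upsilon_3$ | $\gamma_0\alpha_3\beta_3T_1U_1\ll\rho\Gamma^2\min(L_1,L_2)$ | $BL_1L_5/D$ |
| $\tau_3,\upsilon_1$ | $\gamma_0\alpha_3\beta_1T_2U_2\ll\rho\Pi C_1$ | $B/(\sqrt DL_1L_4)$ |

Each entry in the last column is at most $B$, by (5.2).

**(iii)** *We have $\mathbf u=\alpha\mathbf u_0$, $\mathbf u'=\beta\mathbf u_0$, and all $t_i\ne0$.* Since $\mathbf w$ is parallel to $\mathbf u_0$, both $(a_i\tau_i)$ and $(b_i\upsilon_i)$ are multiples of one primitive vector $\mathbf z$ with sum zero and no zero entry. So the number of $(\gamma,\mathbf a,\boldsymbol\tau,\mathbf b,\boldsymbol\upsilon)$ is
$$\lesssim\gamma_0\sum_{\mathbf z}\frac{\rho\Pi}{\max z_i^2}\lesssim\rho\Pi L_4L_5=\rho\sqrt B.$$
These data determine $c_4\alpha+c_5\beta$.

If $\alpha\beta\ne0$, there are $\lesssim\Gamma/\rho$ choices for $(c_4,\alpha,c_5,\beta)$, and the total is $\Gamma\sqrt B\ll B$. Otherwise row $4$ vanishes and $\rho\le L_5$. There are then $\lesssim C_4$ choices, and the total is $BL_5/(\sqrt DL_4)\le B$. ∎

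## 6. Proof of the upper bound

Define $\eta$ by
$$1+\eta=\limsup_{B\to\infty}\frac{\log N(\mathcal U,B)}{\log B}.$$
It is finite, because a point is determined up to $O(1)$ choices by its matrix (2.4) for $g^0$. We assume that $\eta>0$ and seek a contradiction. By (2.3), (2.5) and Lemma 2.1(b), every box satisfies
$$R\lesssim\Big(\prod A_i\Big)^\eta.\tag{6.1}$$

### 6.1. Extremal configurations

**Definition 6.1.** A *configuration* consists, for a sequence $B\to\infty$, of the following data: a box; a measurable subset $\Omega'$ of a fundamental domain for $\Omega_D$; and, for $g\in\Omega'$, sets $S_i(g)$ of points with $h_g\le A_i$.

We require that $\prod S_i(g)$ contains a generic tuple, and that $|S_i(g)|=B^{\nu_i+o(1)}$ uniformly in $g$. We also require each index $i$ to be of one of three kinds, the same for all $g$:

- *single*: $|S_i(g)|=1$;
- *circular*: $\nu_i>0$ and $S_i(g)$ lies on a circle;
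- *spread*: no circle contains more than $B^{-\delta}|S_i(g)|$ points of $S_i(g)$, for a fixed $\delta>0$.

Let $-r$ be the exponent of $\mu(\Omega')$, and let $b$ be that of $\prod A_i$. Put $u_i=\nu_i-m_i$. The *excess* is $\sum u_i-r$.

Four points lie on a circle exactly when a determinant vanishes, and this determinant is linear in each $v_i\otimes\bar v_i$. Suppose a linear form does not vanish on all of $S_i(g)$. Then it vanishes on a proportion $O(B^{-\delta_0})$ of that set, for some fixed $\delta_0>0$. Treating one variable at a time, we find that
$$\text{all but a proportion }O(B^{-\delta_0})\text{ of }\prod S_i(g)\text{ is generic.}\tag{6.2}$$
So the excess is at most the exponent of $R$, and hence at most $\eta b$. We call the configuration *extremal* if $b>0$ and the excess equals $\eta b$.

**Lemma 6.2.** *An extremal configuration exists.*

*Proof.* Choose $B\to\infty$ with $N(\mathcal U,B)=B^{1+\eta+o(1)}$. Each point has a neighbourhood of $g^0$, of volume $\gg1$, inside one of $B^{o(1)}$ dyadic boxes with $\prod A_i\ll B$. So one of these boxes has $R\ge B^{\eta-o(1)}$.

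For each $g$ and $i$, exhaust the set $\{h_g\le A_i\}$ by repeatedly removing a circle which contains as many of the remaining points as possible. Group the steps by the dyadic size $k$ of the set removed. A group with $n$ points lies on at most $n/k$ circles, and it meets every circle in fewer than $2k$ points.

By (2.2) and the pigeonhole principle, we may fix the dyadic sizes $(n_i,k_i)$ while losing only a factor $B^{o(1)}$ in the generic tuples. If $n_i/k_i$ has positive exponent, the index is spread. Otherwise we lose only $B^{o(1)}$ by restricting to one of the circles, or to one point if $n_i=B^{o(1)}$. The resulting excess is at least $\eta$, and $b\le1$. ∎

**Lemma 6.3.** *Take an extremal configuration.*

(a) *We have $u_i\ge\eta b$ for all $i$. In particular, single indices have $m_i<0$.*

(b) *Given a set of spread indices, we may assume that they all have the same $A_i$ and $S_i(g)$.*

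(c) *For a circular index we may assume that*
$$S_i(g)=\{[w_2+aw_1]:1\le a\le|S_i(g)|\},$$
*where $w_1,w_2\in K^2$ are independent and $h_g(w_1)\le A_iB^{-4\nu_i+o(1)}$.*

*Proof.* (a) Lemma 2.4 and (6.2) give $\sum_{j\ne i}u_j\le r$.

(b) For each $i$ in the given set, copy $(A_i,S_i)$ to all the other indices in that set. A generic tuple still exists, since a spread set is not covered by boundedly many circles. The averages of the excess and of $b$ over these new configurations are the original values. Each has excess at most $\eta b$, so equality holds for each. At least one has $b>0$.

(c) Choose vectors $v,v'$ such that $[v],[v'],[v+v']$ are distinct points of $S_i(g)$. The circle is $\mathbb P(\mathbb Qv+\mathbb Qv')$. Let $\Delta_w$ be the product of the three distances between these points at $w$. Then $\prod\Delta_w\ge A_i^{-3}$ by (2.1).

For $u=av+a'v'$, the ratio $\|g_wu\|_w/(\|g_wv\|_w\|(a,a')\|_w)$ lies between $\Delta_w^{\pm O(1)}$, up to constants at infinity. Represent the points of $S_i(g)$ by coprime integer pairs $(a,a')$. The family of norms $\|g_wu\|_w$ then takes $\lesssim1$ values, counting dyadically at infinity. Fix the most frequent value.

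The corresponding upper bounds at the finite places define a lattice in $\mathbb Qv+\mathbb Qv'$. Those at infinity define a symmetric convex body, which contains $\gtrsim|S_i(g)|$ pairwise independent lattice vectors. So there are a reduced basis $w_1,w_2$ and numbers $N_1\ge N_2\ge1$ with $N_1N_2\gtrsim|S_i(g)|$ and
$$h_g(aw_1+a'w_2)\ll A_i\max(|a|/N_1,|a'|/N_2)^4$$
for all integers $(a,a')\neq0$. By pigeonholing, the exponents of $N_1,N_2$ do not depend on $g$.

Suppose that $N_2$ has positive exponent $\zeta$, and put $P=B^{\zeta/2}$. The circle has $\gg N_1N_2/P^2$ points of height $O(A_i/P^4)$, and all but $O(1)$ of them still complete a generic tuple. Using these as $S_i(g)$ raises the excess and lowers $b$, which is impossible. Hence $N_2=B^{o(1)}$, and (c) follows after multiplying $A_i$ by a constant. ∎

### 6.2. Moving three points

**Proposition 6.4.** *An extremal configuration has at least three single indices.*

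*Proof.* Suppose that $1,2,3$ are not single. By Lemma 6.3, the spread indices among them share one set $S$, and the circular ones are progressions. Put $P=B^\zeta$, where $0<\zeta<\min(\delta_0/3,\nu_1,\nu_2,\nu_3)$.

All but $B^{o(1)}$ fields have $\gg P/\log P$ split primes in $(P,2P]$. This is Linnik's argument: apply the large sieve to $(\sum_{P<p\le2P}\chi(p))^k$, with $k$ fixed and $P^k\ge D^2$. By (2.6) we may discard the exceptional fields.

Fix $g\in\Omega'$ and $(v_4,v_5)\in S_4\times S_5$. Let $\mathfrak p$ be a split prime of norm $p\in(P,2P]$. By (2.1), two things hold for all but $O(1)$ such primes.

- Each progression puts a proportion at least $1/2p$ of its points in every residue class other than that of its $w_1$.
- At least half of $S$ avoids the classes of $v_4$, of $v_5$, and of these points $w_1$.

By Hölder's inequality, a proportion $\gg P^{-2}$ of $S_1\times S_2\times S_3$ therefore satisfies
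$$v_1\equiv v_2\equiv v_3\not\equiv v_4,v_5\pmod{\mathfrak p}.\tag{6.3}$$
This gives $\gtrsim P^{-1}\prod|S_i|$ pairs $(\mathfrak p,\mathbf v)$. By (6.2), only $O(PB^{-\delta_0}\prod|S_i|)$ of them are not generic, which is negligible. After unfolding, the triples $(x,g,\mathfrak p)$ in the box which satisfy (6.3) have measure at least $B^{(1+\eta)b-o(1)}/P$.

For each such triple, take a step at $\mathfrak p$ towards the class of $v_1$, arriving at $g'$. Then $(x,g')$ lies in the box
$$(D;\ A_1/P,\ A_2/P,\ A_3/P,\ 2PA_4,\ 2PA_5).$$
For $g'$, the points $v_4,v_5$ are congruent at $\mathfrak p$, which leaves $O(1)$ possible primes. The vertex of $g$ is then recovered by a step towards $v_4$. So the map has bounded multiplicity.

The new box thus has $R\ge B^{\eta b-o(1)}$, while $\prod A_i=B^{b-\zeta+o(1)}$. This contradicts (6.1). ∎

### 6.3. Locating the remaining configurations

**Proposition 6.5.** *Some extremal configuration satisfies (5.1).*

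*Proof.* Let $3,4,5$ be single, with $u_3\le u_4\le u_5$. Put $s=u_3+u_4+u_5=-(m_3+m_4+m_5)$. Apply Lemma 6.3(b) and (c) to the indices $1,2$. It suffices to prove
$$\min(m_1,m_2)\le u_3\qquad\text{and}\qquad m_1+m_2+\max(0,\min(m_1,m_2))\le s.\tag{6.4}$$

For the first inequality, assume $u_1\ge u_2$ and suppose that $m_1\ge u_3$. Let $0<\delta<\eta b$. We use Proposition 4.2 with $A=A_1$ and $n=B^{\nu_1-o(1)}$. If its condition on $d_\infty(v_4,v_5)$ holds on half of $\Omega'$, then
$$r\ge2u_1+u_4+u_5+\min\big(m_1,\tfrac12(u_4+u_5)\big)\ge\sum u_i.$$
Otherwise apply Lemma 2.4 to the indices $1,3,4,5$, with $J=B^{u_1-\delta-o(1)}$. This gives $r\ge2u_1+s-\delta$. In both cases the excess is at most $\delta$, a contradiction.

The second inequality is clear if $1$ and $2$ are both single. It follows from the first if both are spread, since then $m_1=m_2$.

In the remaining cases $\{1,2\}=\{i,j\}$, where $j$ is not single and $i$ is single or circular. Every $g\in\Omega'$ has a point of height at most $A_iB^{-4\nu_i+o(1)}$. Proposition 4.1 with $A=A_j$ gives
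$$r\ge(4\nu_i-m_i)+(2\nu_j-m_j)=u_i+3\nu_i+2u_j+m_j.$$
Since $r<\sum u_i$, we get $m_j+3\nu_i<s$. As $\nu_i\ge\max(0,m_i)$, this implies (6.4). ∎

### 6.4. Moving the quadric

Take the configuration of Proposition 6.5, and rename the parameter so that $\prod A_i=B$. Then
$$\sum_x\operatorname{vol}\{g:h_g(v_i)\le A_i\}\ge B^{1+\eta-o(1)}.$$
By Lemma 2.1(b), the points with $H(x)\le B^{1-\delta}$ contribute negligibly for each fixed $\delta>0$, and each other point contributes $\lesssim B^{\delta/2}$. So at least $B^{1+\eta-o(1)}$ points occur. By Lemma 2.2 there are at least $B^{1+\eta-o(1)}$ solutions $(\mathbf e,\mathbf c)$.

For fixed $\mathbf c$ with no zero entry, the matrices with $\mathbf e\mathbf c=0$ form a lattice of rank $5$. Put $P=B^{\eta/10}$. A symmetric convex body in $\mathbb R^5$ is covered by $O(P^5)$ translates of its dilate by $1/2P$. Take differences in the translate which contains most lattice points. This shows that the number of solutions is at most $O(P^5)$ times the number of solutions with $|e_{ij}|\le L_iL_j/P$.

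Among the latter, at most $B^{1+o(1)}$ are degenerate, by Proposition 5.1. By Lemma 2.3 and the definition of $\eta$, the non-degenerate ones number $\lesssim(B/P^5)^{1+\eta}$. Therefore
$$B^{1+\eta-o(1)}\le P^5B^{1+o(1)}+P^{-5\eta}B^{1+\eta+o(1)},$$
which is false. So $\eta\le0$, and Theorem 1.1(a) follows. ∎

## 7. Proof of the lower bound

Let $\mathcal W$ be the lattice of matrices $\mathbf y$ with zero row sums. It has rank $5$. A general $\mathbf y$ describes five points on a smooth quadric surface, and hence an unordered pair of points of $M_{0,5}$. Conversely, the row sums fix the Gram matrix of such a pair up to a scalar. So $\mathbb P(\mathcal W)$ is birational to $\operatorname{Hilb}^2X$.

By the theorem of Cohen and Serre [Ser, Chapter 13], a thin subset of $\mathbb Z^5$ has $O(Y^{9/2}\log Y)$ elements of size at most $Y$. So all but this many $\mathbf y$ with $|\mathbf y|\le Y$ give points of $\mathcal U'$.

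We need two facts about $\mathcal W$. Each row maps $\mathcal W$ onto the rank $3$ lattice of vectors with sum zero, as one sees from $4$-cycles with alternating signs. Also, $y_{12}+y_{13}+y_{23}=y_{45}$ shows that if two rows are divisible by a prime $p$, then so is $\mathbf y$.

Fix a small $\delta>0$ and powers of two $C_1,\dots,C_5\in[B^{\delta/2},B^\delta]$. There are $\gg\prod C_i$ tuples of pairwise coprime integers $c_i\in(C_i,2C_i]$ which are coprime to $30$. Put $Y=c_0(B\prod C_i^2)^{1/5}$, with $c_0$ a small constant.

The $\mathbf y$ whose $i$-th row is divisible by $c_i$, for every $i$, form a sublattice of index $\prod c_i^3$. In this sublattice, the density of those with the $i$-th row divisible by $pc_i$ for some $i$ is at most $5p^{-3}+p^{-2}1_{p\mid\prod c_i}$. The sum of these bounds over all primes is below $0.93$. Primes $p>Y^{1/10}$ account for only $O(Y^{24/5})$ matrices of size at most $Y$.

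So, for small $\delta$, there are $\gg Y^5/\prod C_i^3$ matrices with $|\mathbf y|\le Y$ which give a point of $\mathcal U'$ and whose $i$-th row has greatest common divisor exactly $c_i$. Such a $\mathbf y$ is primitive and determines $\mathbf c$.

The matrix $(y_{ij}/c_ic_j)$ is integral. Lemma 2.3 with $L_i=\sqrt Y/C_i$ shows that the point has height $\ll Y^5/\prod C_i^2$, which is at most $B$ if $c_0$ is small enough. Each of the $\gg(\log B)^5$ choices of $(C_i)$ therefore produces $\gg B$ points, and different choices produce different points. This proves Theorem 1.1(b). ∎
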